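\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem*{rmks}{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Coordinate Distribution of Gaussian Primes\\ at the Optimal Level}
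\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

Every prime $p\equiv1\pmod 4$ can be written in just one way as $4k^2+\ell^2$ with $k,\ell$ positive integers. Since Hecke one has known how the points $(k,\ell)$ are distributed in sectors and in fixed residue classes. Finer questions about the two coordinates lead to the sums
\begin{equation}\label{G}
G(x)=\mathop{\sum\sum}_{4k^2+\ell^2\le x}\beta_k\gamma_\ell\,\Lambda(4k^2+\ell^2).
\end{equation}

Much is known when one coordinate is left free. E.~Fouvry and H.~Iwaniec [FoIw] allowed the other to carry an essentially arbitrary dense sequence, for instance the primes. Later work reached the squares [FrIw1], the squares of primes [HL], the integers with missing digits [Pr] and general sparse sets [Me].

Weights on both coordinates were taken up by J.~Friedlander and H.~Iwaniec [FrIw2]. For the first coordinate they take sieve weights of level $y$,
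\begin{equation}\label{beta}
\beta_k=\sum_{h\mid k}\lambda_h,\qquad |\lambda_h|\le1,\qquad \lambda_h=0\ \text{ unless $h\le y$ and $h$ is squarefree}.
\end{equation}
Their $\gamma_\ell$ is supported on odd primes, is bounded by $\log\ell$ and obeys the Siegel--Walfisz theorem. We retain only two consequences of these assumptions. For $L\ge2$, all classes $a\pmod q$, some $C$ and every $B$, we ask that
\begin{equation}\label{gamma}
\sum_{\ell\le L}|\gamma_\ell|^2\ll L(\log L)^{C},\qquad
\sum_{\substack{\ell\le L\\ \ell\equiv a\,(q)}}\gamma_\ell=1_{(a,q)=1}\frac{L}{\varphi(q)}+O_B\bigl(L(\log L)^{-B}\bigr).
\end{equation}
Let $\chi$ be the non-principal character modulo $4$. Let $g$ be multiplicative, with $g(p)=1/(p-2)$ for $p\equiv1\pmod4$ and $g(p)=1/p$ otherwise, and put
\[
V=\sum_h\lambda_hg(h),\qquad \kappa=\prod_p\Bigl(1-\frac{\chi(p)}{(p-1)(p-\chi(p))}\Bigr).
\]
The main theorem of [FrIw2] states that
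\begin{equation}\label{FI}
G(x)=\kappa Vx+O\bigl(x(\log x)^{-A}\bigr)
\end{equation}
for every $A$, provided that $y=x^\theta$ with $\theta<\frac1{12}$. This produces primes $4k^2+\ell^2$ with $\ell$ prime and $k$ having at most seven prime factors. The full range $\theta<\frac12$ appears in the appendix of that paper as a hypothesis.

Since then B.~Green and M.~Sawhney [GS] have obtained the asymptotic formula for $\beta=\gamma=\Lambda$, and N.~Achenjang and K.~Woo [AW] have extended it to several linear forms. In both works the relative error is $(\log\log x)^2/\log x$. In [GS] it arises because the congruence sums are controlled only for moduli of norm somewhat below $\sqrt x$, so that the products of two Gaussian primes of nearly equal size have to be discarded by an upper bound sieve. Such a step is too costly for \eqref{FI}, and we know of no extension of the range $\theta<\frac1{12}$ in the literature.

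We prove \eqref{FI} in the whole range in which it is true.

\begin{thm}[Main Theorem]\label{MT}
Let $1\le y\le\sqrt x$, and let $\beta_k$, $\gamma_\ell$ satisfy \eqref{beta}, \eqref{gamma}. Then, for every $A>0$,
\begin{equation}\label{main}
G(x)=\kappa Vx+O\Bigl(y\sqrt x\log\frac{2\sqrt x}{y}+x(\log x)^{-A}\Bigr),
\end{equation}
where the implied constant depends only on $A$ and the constants in \eqref{gamma}. The first error term is best possible. If $\lambda_h=\mu^2(h)$ for all $h\le y$, then
\[
G(x)=\kappa Vx-\mathcal R+O\bigl(x(\log x)^{-A}\bigr)\quad\text{with}\quad \mathcal R\asymp y\sqrt x\log\frac{2\sqrt x}{y}.
\]
\end{thm}

\begin{rmks}
In particular every $\theta<\frac12$ is admissible. More precisely, for a given $A>0$ the formula \eqref{FI} holds for all weights of level $y\le\sqrt x$ if and only if
\[
y\ll \sqrt x\,(\log x)^{-A}(\log\log x)^{-1}.
\]
It holds with the error term $o(x)$ if and only if $y=o(\sqrt x)$.
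\end{rmks}

The reason behind MT is that no assumption at all is needed on either coordinate. For a prime $p$ and a squarefree $q$ put
\[
t_p(n)=1_{p\nmid n}\Bigl(1-\frac1p\Bigr)^{-1}\Bigl(1-\frac{\chi(p)}p\Bigr)^{-1}-1,\qquad t_q(n)=\prod_{p\mid q}t_p(n).
\]
In the manner of [HB2] we model the primes by a truncated singular series,
\begin{equation}\label{model}
\Lambda^\sharp(n)=\frac4\pi\sum_{q\le Q}\mu^2(q)\,t_q(n).
\end{equation}

\begin{thm}[Arbitrary Coefficients Theorem]\label{ACT}
For every $A>0$ there is $B>0$ such that, if $(\log x)^B\le Q\le x^{1/10}$, then for all complex numbers $\beta_k$, $\gamma_\ell$ we have
\[
\mathop{\sum\sum}_{4k^2+\ell^2\le x}\beta_k\gamma_\ell\,(\Lambda-\Lambda^\sharp)(4k^2+\ell^2)\ll_A
\frac{\sqrt x}{(\log x)^{A}}\Bigl(\sum_{k\le\sqrt x}|\beta_k|^2\Bigr)^{\frac12}\Bigl(\sum_{\ell\le\sqrt x}|\gamma_\ell|^2\Bigr)^{\frac12}.
\]
\end{thm}

We pass from ACT to MT through a statement about almost all individual $k$. Put
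\[
S_k=\sum_{\ell\le\sqrt{x-4k^2}}\gamma_\ell\,\Lambda(4k^2+\ell^2),\qquad
\mathfrak S(k)=\frac{8c}\pi\prod_{\substack{p\mid k\\ p\equiv1(4)}}\frac{p-1}{p-3},
\]
where
\[
c=\prod_{p\equiv1(4)}\Bigl(1-\frac3p\Bigr)\Bigl(1-\frac1p\Bigr)^{-3}\prod_{p\equiv3(4)}\Bigl(1-\frac1{p^2}\Bigr)^{-1}.
\]

\begin{thm}[Variance Theorem]\label{VT}
If $\gamma_\ell$ satisfies \eqref{gamma}, then for every $A>0$
\[
\sum_{k\le\sqrt x/2}\bigl|S_k-\mathfrak S(k)\sqrt{x-4k^2}\bigr|^2\ll x^{3/2}(\log x)^{-A}.
\]
\end{thm}

For $\gamma=\Lambda$ this is the Bateman--Horn conjecture for the pair $\ell$, $\ell^2+4k^2$, for almost all $k$. Taking $\beta$ to be $\Lambda_r=\mu*(\log)^r$, we also obtain the conjecture (1.2) of [FrIw2] for every $r$, with all lower order terms. For $r=1$ the asymptotic formula is that of [GS].

\begin{thm}[$G_r$]\label{Gr}
For each $r\ge1$ there is a polynomial $P_r$ of degree $r-1$ with leading coefficient $r$ such that, for every $A>0$,
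\[
\mathop{\sum\sum}_{4k^2+\ell^2\le x}\Lambda_r(k)\Lambda(\ell)\Lambda(4k^2+\ell^2)=cxP_r(\log\sqrt x)+O\bigl(x(\log x)^{-A}\bigr).
\]
\end{thm}

The saving is limited to powers of $\log x$ only by our use of theorems of Siegel--Walfisz type. In the Appendix we show that a zero-free half-plane gives \eqref{FI} with a power saving for $\gamma=\Lambda$ and every $\theta<\frac12$. That is our only conditional result.

We now describe the proof. Its core is Proposition \ref{primes}: a sum over Gaussian primes with weights on both coordinates is small unless the weights are biased on arithmetic progressions. Three kinds of sums enter.

The congruence sums with moduli of norm below $x^{1/2-\varepsilon}$ are treated in Section 3.

Section 4 deals with a smooth sum over moduli of norm near $\sqrt x$, the estimate whose absence is pointed out in [GS, Section 1.2]. We use the fact that the Fourier transform of a product weight is again a product weight. It has to be summed over the Farey fractions of $\Q(i)$. The fine structure of Farey fractions is governed by a horosphere (compare [Ma]), and the required cancellation follows from mixing of order four [BEG].

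The bilinear forms occupy Sections 5--7. The idea of attacking them by concatenation of box norms is due to Green and Sawhney, who then use the inverse theorem for the Gowers norms and the uniformity of the primes. Our weights have no such uniformity. Instead we use the degree lowering method of Peluse and Prendiville [PP]. It applies here because we take differences in the real direction only, after which the weight on the first coordinate depends only on the real part of the multiplier.

\section{Conventions}

Gothic letters and $z$ denote Gaussian integers, and $\tau$, $\mu$ also denote the divisor and M\"obius functions of the ideals they generate. We write $\E$ for an average, and we call a function $1$-bounded if its modulus is at most $1$.

Until the end of Section 8, $N$ is large, $f_1$ and $f_2$ are $1$-bounded functions supported on the integers of $[1,N]$, and
\[
w(u+iv)=f_1(u)f_2(v).
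\]
The \emph{bias} of such a function $f$ is
\[
\D(f)=\frac1N\Bigl(1+\max_{\mathcal P}\Bigl|\sum_{u\in\mathcal P}f(u)\Bigr|\Bigr),
\]
where $\mathcal P$ runs over the finite arithmetic progressions. Restricting $f$ to an interval does not increase its bias.

We can afford to lose any fixed power of a parameter $\delta$ with
\begin{equation}\label{delta}
N^{-\sigma}\le\delta\le1/\log N.
\end{equation}
We write $U\lesssim U'$ if $U\le\delta^{-C}U'$ for some constant $C$, and ``many'' means a proportion $\gtrsim1$. In each statement, the constants in the conclusion depend only on those in the hypotheses and on the fixed number $\varepsilon>0$ introduced below. The constant $\sigma>0$ in \eqref{delta} is taken small enough in terms of all of these. Thus a power of $\log N$ is $\lesssim1$, while a fixed positive power of $N$ exceeds every quantity $\lesssim1$ that we meet. We often use that a bounded non-negative quantity with average $\gtrsim1$ is $\gtrsim1$ at many points.

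We need a standard consequence of Weyl's inequality.

\begin{lem}\label{weyl}
There is an absolute constant $C_0$ with the following property. Let $0<t\le\frac12$, $M\ge t^{-C_0}$ and $0<\rho\le t^{C_0}$. If $\|\theta_2b^2+\theta_1b+\theta_0\|\le\rho$ for at least $tM$ integers $|b|\le M$, then there is $1\le q\le t^{-C_0}$ such that
\[
\|q\theta_j\|\le t^{-C_0}\rho M^{-j},\qquad j=0,1,2.
\]
\end{lem}

\begin{proof}
For $j=1,2$ see [GT, Lemma 4.5]. The case $j=0$ follows on inserting one admissible $b$.
\end{proof}

\section{The congruence sums}

Fix $\varepsilon>0$ and let
\begin{equation}\label{MRH}
1\le M\le N^{1/2-\varepsilon},\qquad R=N/M,\qquad H=\lfloor N/M^2\rfloor .
\end{equation}
Then $H\ge N^\varepsilon$ and $HM\asymp R$. We write $\fm=a+ib$, $P=a^2+b^2$ and $\fn=n_1+in_2$. The average $\E_\fm$ is over $|a|,|b|\le M$, and $\fm\sim M$ means $M/2<|\fm|\le M$. Put
\[
K(\theta)=\bigl|\E_{1\le s\le H}\,e(s\theta)\bigr|^2\le\min\bigl(1,(H\|\theta\|)^{-2}\bigr).
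\]

By a \emph{product family} we mean a family of functions
\[
W_\fm(\fn)=F_a(\re\fm\fn)\,F'_\fm(\im\fm\fn),
\]
where $F_a$, $F'_\fm$ are $1$-bounded and supported on $[1,N]$, and $F'_\fm=0$ unless $\fm\sim M$. It is essential that $F_a$ does not depend on $b$. Each $W_\fm$ is supported on $|\fn|\le3R$.

\begin{lem}\label{twist}
Let $W_\fm$ be a product family with
\[
\E_\fm\Bigl|\sum_\fn W_\fm(\fn)e(\phi_1n_1+\phi_2n_2)\Bigr|\gtrsim R^2 .
\]
Suppose that $M\ge N^\varepsilon$ or that $\phi_1=\phi_2=0$. Then
\begin{itemize}
\item[(i)] $\D(F_a)\gtrsim1$ for some $a$;
\item[(ii)] $\|q\phi_1\|+\|q\phi_2\|\lesssim1/R$ for some positive integer $q\lesssim1$.
\end{itemize}
\end{lem}

\begin{proof}
The shift $\fn\to\fn+s\overline\fm$ adds $sP$ to $\fm\fn$. Averaging over $1\le s\le H$, we may therefore replace $F_a(u)$ in the inner sum by
\[
F^*(u)=\E_s\,F_a(u+sP)\,e\bigl(s(a\phi_1-b\phi_2)\bigr).
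\]
This function is supported on an interval of length $2N$. Given $\re\fm\fn$, the number $\im\fm\fn$ is determined modulo $P/(a,b)$, so it takes $O((a,b)N/M^2)$ values in $[1,N]$. By Cauchy's inequality the inner sum is
\[
\ll (a,b)\,R^2\Bigl(\frac1N\sum_u|F^*(u)|^2\Bigr)^{\frac12}.
\]
It is also $O(R^2)$, and only $O(M^2/Y)$ of the $\fm\sim M$ have $(a,b)>Y$. So we may restrict to $(a,b)\lesssim1$. With $\widehat F_a(\xi)=\sum_uF_a(u)e(-u\xi)$, Parseval's formula gives
\[
\E_a\int_0^1|\widehat F_a(\xi)|^2\;\E_b\,1_{\fm\sim M}\,K\bigl(\xi b^2-\phi_2b+a^2\xi+a\phi_1\bigr)\,d\xi\gtrsim N .
\]
We have $\int|\widehat F_a|^2\le N$. Hence for many $a$ there is a set $\mathcal X_a$, with $\int_{\mathcal X_a}|\widehat F_a|^2\gtrsim N$, on which the average over $b$ is $\gtrsim1$. For $\xi\in\mathcal X_a$, Lemma \ref{weyl} provides $q\lesssim1$ with
\begin{equation}\label{three}
\|q\xi\|\lesssim1/N,\qquad \|q\phi_2\|\lesssim1/R,\qquad \|q(a^2\xi+a\phi_1)\|\lesssim1/H .
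\end{equation}
If $M$ is too small for that lemma to apply, then $M\lesssim1$ and $\phi_1=\phi_2=0$, and \eqref{three} holds with $q=P$ for a suitable $b$.

By the first inequality in \eqref{three}, $\mathcal X_a$ has measure $\lesssim1/N$. Thus $|\widehat F_a(\xi)|\gtrsim N$ for some $\xi\in\mathcal X_a$. Partial summation in each class modulo $q$ gives $|\widehat F_a(\xi)|\lesssim N\D(F_a)$, and (i) follows.

For (ii) we may assume $M\ge N^\varepsilon$. The first and third inequalities in \eqref{three} give $\|qa\phi_1\|\lesssim1/H$, and one $q$ serves for many $a$. By Lemma \ref{weyl} we get $\|q'q\phi_1\|\lesssim1/R$ for some $q'\lesssim1$. Together with the second inequality this proves (ii).
\end{proof}

The congruence sums are
\[
A_\fd=\sum_\fn w(\fd\fn),\qquad \fd\ne0 .
\]

\begin{prop}\label{typeI}
Let $B$ be fixed. If $\sum_{|\fd|\le N^{1/2-\varepsilon}}\tau(\fd)^B|A_\fd|\gtrsim N^2$, then $\D(f_1)\gtrsim1$.
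\end{prop}

\begin{proof}
Cauchy's inequality and the bound $A_\fd\ll N^2|\fd|^{-2}$ remove the divisor function. Choose a dyadic range $\fd\sim M$ which contributes $\gtrsim N^2$, and apply Lemma \ref{twist}(i).
\end{proof}

\section{Moduli near the square root}

The next result replaces a smooth sum over the critical moduli by a sum over smaller ones. The parameter $\delta$ plays no role in this section.

\begin{prop}\label{middle}
Let $\eta>0$ be a sufficiently small absolute constant. Let $\psi$ be real, smooth and supported on $[\frac12,2]$, with $\psi^{(j)}\ll_j1$. If $M\le N^{1/2+\eta}$ and $0<|\fr|\le N^{2\eta}$, then
\[
\sum_\fm\psi\Bigl(\frac{|\fm|}M\Bigr)A_{\fr\fm}\ll(\log N)\sum_{|\fa|\le N^{1/2-3\eta}}|A_{\fr\fa}|+N^{2-10\eta}.
\]
\end{prop}

We work on $X=SL_2(\Z[i])\backslash SL_2(\C)$ with its invariant probability measure. Put
\[
\mathbf n(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad
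\mathbf a=\begin{pmatrix}N^{-1/2}&0\\0&N^{1/2}\end{pmatrix}.
\]
For $g\in X$ let $\mathrm{ht}(g)$ be the larger of $1$ and the reciprocal length of a shortest non-zero vector of $\Z[i]^2g$. For $\Xi\in C_c^\infty(X)$ put
\[
\mathcal S(\Xi)=\max_\partial\ \sup_g\ \mathrm{ht}(g)^d\,|\partial\,\Xi(g)|,
\]
where $\partial$ runs over the monomials of degree at most $d$ in a fixed basis of the Lie algebra. For $d$ large this dominates any given Sobolev norm. The action of $SL_2(\C)$ on $X$ has a spectral gap, so [BEG, Theorem 1.1] gives the following.

\begin{lem}\label{mixing}
There are $d\ge1$ and $\sigma_1>0$ such that, for $2\le r\le4$, $\Xi_j\in C_c^\infty(X)$ and $g_j\in SL_2(\C)$,
\[
\int_X\prod_{j\le r}\Xi_j(gg_j)\,dg-\prod_{j\le r}\int_X\Xi_j\ll\Bigl(\min_{j\ne l}\|g_j^{-1}g_l\|\Bigr)^{-\sigma_1}\prod_{j\le r}\mathcal S(\Xi_j).
\]
\end{lem}

Margulis' thickening argument then yields, for some $\sigma_2>0$,
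\begin{equation}\label{horo}
\int_{\C/\Z[i]}\Xi(\mathbf n(\xi)\mathbf a)\,d\xi=\int_X\Xi+O\bigl(N^{-\sigma_2}\mathcal S(\Xi)\bigr).
\end{equation}
Indeed, let $\mathbf b$ be lower triangular and within a small distance $\rho$ of the identity. Then $\mathbf a^{-1}\mathbf b\mathbf a$ is within $O(\rho)$ of the identity, so replacing $\mathbf n(\xi)\mathbf a$ by $\mathbf n(\xi)\mathbf b\mathbf a$ costs $O(\rho\,\mathcal S(\Xi))$. A smooth average over $\mathbf b$ turns the integral into $\int_X\Xi(g\mathbf a)\Xi_0(g)\,dg$, where $\Xi_0$ is a probability density with $\mathcal S(\Xi_0)\ll\rho^{-O(1)}$. Now apply Lemma \ref{mixing} with $r=2$, and take $\rho$ to be a small negative power of $N$.

\begin{proof}[Proof of Proposition \ref{middle}]
We begin by removing the small denominators. Consider the Ramanujan sums
\[
c_\fd(z)=\sum_{\substack{\fh\ (\mathrm{mod}\ \fd)\\(\fh,\fd)=1}}e\Bigl(\re\frac{\fh z}{\fd}\Bigr)=\frac14\sum_{\fa\mid\fd,\ \fa\mid z}\mu(\fd/\fa)|\fa|^2 .
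\]
The indicator of $\fm\mid z$ is $\frac14|\fm|^{-2}\sum_{\fd\mid\fm}c_\fd(z)$. Hence our sum equals
\[
\sum_{\fd\neq0}\frac{\varpi(|\fd|)}{|\fd|^2}\sum_zc_\fd(z)w(\fr z),\qquad
\varpi(t)=\frac14\sum_{\mathfrak e\ne0}|\mathfrak e|^{-2}\psi\Bigl(\frac{t|\mathfrak e|}M\Bigr).
\]
Here $t^j\varpi^{(j)}(t)\ll_j1$, and $\varpi(t)=0$ for $t>2M$. Split $\varpi=\varpi_0+\varpi_1$ smoothly, with $\varpi_0$ supported on $t\le N^{1/2-3\eta}$ and $\varpi_1$ on $t\ge\frac12N^{1/2-3\eta}$. By the second formula for $c_\fd$, the part with $\varpi_0$ is bounded by the first term in the proposition. Call the other part $T$.

Next we write $T$ as an integral over a horosphere. With $\widehat w(\xi)=\sum_zw(z)e(\re\xi z)$ we have
\[
T=\frac1{|\fr|^2}\sum_{\fd\ne0}\frac{\varpi_1(|\fd|)}{|\fd|^2}\sum_{\substack{\fh\ (\mathrm{mod}\ \fr\fd)\\(\fh,\fd)=1}}\widehat w\Bigl(\frac{\fh}{\fr\fd}\Bigr).
\]
Fix a smooth even probability density $\upsilon$ supported on $[-\frac18,\frac18]$. Its Fourier transform satisfies $\widehat\upsilon\ge\frac12$ on $[-1,1]$. Put
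\[
\Psi(\zeta)=\upsilon(\re\zeta)\upsilon(\im\zeta),\qquad w_1(u+iv)=\frac{w(u+iv)}{\widehat\upsilon(u/N)\widehat\upsilon(v/N)},
\]
with $w_1=0$ off the support of $w$. Then $\widehat w(\xi_0)=N^2\int_\C\widehat w_1(\xi)\Psi(N(\xi-\xi_0))\,d\xi$. Define
\[
\mathcal E(g)=\sum_{(\fd,\fh)=1}\Phi\bigl((\fd,-\fh)g\bigr),\qquad
\Phi(v_1,v_2)=\frac{\varpi_1(\sqrt N|v_1|)}{|v_1|^2}\,\Psi\Bigl(\frac{v_2}{\fr v_1}\Bigr).
\]
This is a real function on $X$. For $g=\mathbf n(\fr\xi)\mathbf a$ we have $v_1=\fd/\sqrt N$ and $v_2/\fr v_1=N(\xi-\fh/\fr\fd)$. Therefore
\begin{equation}\label{Tint}
T=\frac N{|\fr|^2}\int_{\C/\Z[i]}\widehat w_1(\xi)\,\mathcal E(\mathbf n(\fr\xi)\mathbf a)\,d\xi .
\end{equation}
Since $\int\widehat w_1=w_1(0)=0$, we may replace $\mathcal E$ here by $\mathcal E_0=\mathcal E-\int_X\mathcal E$.

Put $Y=N^{4\eta}$. The function $\Phi$ is supported on vectors of length between $1/Y$ and $Y$, and its derivatives of any fixed order are $\ll Y^{O(1)}$. Two primitive vectors of $\Z[i]^2g$ are either associates or have determinant of modulus at least $1$. Hence $\mathcal E(g)=0$ if $\mathrm{ht}(g)>Y$. Otherwise the sum defining $\mathcal E(g)$ has $O(Y^8)$ non-zero terms. It follows that $\mathcal E\in C_c^\infty(X)$ and $\mathcal S(\mathcal E)\ll Y^{O(1)}$. All exponents $O(1)$ in this proof are absolute.

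Now we use the product structure. We have $\widehat w_1(\xi_1+i\xi_2)=p_1(\xi_1)p_2(\xi_2)$ with $\int_0^1|p_j|^2\le4N$. In \eqref{Tint} shift $\xi$ by $(s+it)/N$ and average over real $s,t\in[0,Z]$, where $Z\ge1$. Note that
\[
\mathbf n(\fr\xi+\fr\zeta/N)\,\mathbf a=\mathbf n(\fr\xi)\,\mathbf a\,\mathbf n(\fr\zeta).
\]
For fixed $\xi$, two applications of Cauchy's inequality bound the average over $s,t$ by
\[
\bigl(\E_s|p_1(\xi_1+s/N)|^2\bigr)^{\frac12}\bigl(\E_t|p_2(\xi_2+t/N)|^2\bigr)^{\frac12}\,\mathcal K(\xi)^{\frac14},
\]
where
\[
\mathcal K(\xi)=\E_{s,s',t,t'}\prod_\zeta\mathcal E_0\bigl(\mathbf n(\fr\xi)\,\mathbf a\,\mathbf n(\fr\zeta)\bigr)\ge0
\]
and $\zeta$ runs over $s+it$, $s'+it$, $s+it'$, $s'+it'$. Integrating over $\xi$ we get, by H\"older's inequality,
\begin{equation}\label{TK}
T\ll N^2\Bigl(\int_{\C/\Z[i]}\mathcal K(\xi)\,d\xi\Bigr)^{\frac14}.
\end{equation}

The map $\xi\mapsto\fr\xi$ preserves the measure on $\C/\Z[i]$. The quadruples with $|s-s'|<\sqrt Z$ or $|t-t'|<\sqrt Z$ contribute $\ll Y^{O(1)}Z^{-1/2}$ to the integral. For the others, open $\mathcal E_0=\mathcal E-\int_X\mathcal E$. Each non-empty product of the functions $g\mapsto\mathcal E(g\,\mathbf n(\fr\zeta))$ has norm $\mathcal S\ll(YZ)^{O(1)}$. We apply \eqref{horo} to it, and then Lemma \ref{mixing}. The sixteen main terms cancel, so
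\[
\int_{\C/\Z[i]}\mathcal K(\xi)\,d\xi\ll Y^{O(1)}\bigl(Z^{O(1)}N^{-\sigma_2}+Z^{-\sigma_1/2}+Z^{-1/2}\bigr).
\]
For $Z$ a small power of $N$ this is $\ll Y^{O(1)}N^{-\sigma_3}$, with an absolute $\sigma_3>0$. By \eqref{TK} we have $T\ll N^{2-10\eta}$ once $\eta$ is small enough.
\end{proof}

\section{Interlude: box norms}

The material of this section is known. The concatenation argument is that of [Ku] and [KKL], which build on [PP]. We include the short proofs in the form we need.

Let $\bh=(h_1,\dots,h_j)$, $j\ge1$, have independent random entries. A function $\Gamma(\bh)$ is \emph{degenerate} if it is a product of $1$-bounded functions, each independent of at least one $h_l$. For such $\Gamma$, $j$ applications of Cauchy's inequality give
\begin{equation}\label{gcs}
\bigl|\E_\bh\,\Xi(\bh)\Gamma(\bh)\bigr|^{2^j}\le\E_{\bh^0,\bh^1}\prod_{\omega\in\{0,1\}^j}\mathcal C^{|\omega|}\,\Xi(\bh^\omega).
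\end{equation}
Here $\bh^0,\bh^1$ are independent copies of $\bh$, $\bh^\omega=(h_1^{\omega_1},\dots,h_j^{\omega_j})$, and $\mathcal C$ is complex conjugation. If $\Xi$ and $\Gamma$ depend on further variables, H\"older's inequality allows us to average over these on both sides.

Let $\G$ be a finite abelian group and let $\Theta$ be $1$-bounded on $\G$. Put $\Delta_h\Theta(n)=\Theta(n+h)\overline{\Theta(n)}$, $\Delta_\bh=\Delta_{h_1}\cdots\Delta_{h_j}$ and $\Sigma\bh=h_1+\dots+h_j$. For probability measures $\nu_1,\dots,\nu_j$ on $\G$ define
\[
U(\Theta;\nu_1,\dots,\nu_j)=\E_{n\in\G}\,\E_{\bh,\bh'}\,\Delta_{\bh'-\bh}\Theta(n),
\]
where $h_l,h_l'$ have the law $\nu_l$ and all are independent. This is the average over $n$ of the right side of \eqref{gcs} for $\Xi(\bh)=\Theta(n+\Sigma\bh)$. It lies in $[0,1]$ and is symmetric in the measures.

\begin{lem}\label{concat}
Let $j\ge0$, let $\nu_0^\iota,\dots,\nu_j^\iota$ depend on a random index $\iota$, and let $\iota'$ be an independent copy of $\iota$. Then
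\[
\bigl(\E_\iota U(\Theta;\nu_0^\iota,\dots,\nu_j^\iota)\bigr)^{2^{2j+1}}\le
\E_{\iota,\iota'}U(\Theta;\nu_0^\iota*\nu_0^{\iota'},\nu_1^\iota,\dots,\nu_j^\iota,\nu_1^{\iota'},\dots,\nu_j^{\iota'}).
\]
The same holds if any measures independent of $\iota$ are added to both lists.
\end{lem}

\begin{proof}
Up to conjugation, the product defining $U$ on the left contains the two factors $\overline{\Theta(n)}$ and $\Theta(n+h_0'-h_0)$. For every other factor there is an $l\ge1$ such that it depends on $n,h_l$ only through $n-h_l$.

Remove $\overline{\Theta(n)}$ by Cauchy's inequality in $n$. This duplicates $\iota$ and the variables $h_l,h_l'$; call the copies $\iota'$, $k_l,k_l'$. If $j=0$ we are done. Otherwise replace $n$ by $n+\sum_{l\ge1}(h_l+k_l)$. The other factors now form a degenerate function of the $2j$ variables $h_l,k_l$ with $l\ge1$. The two remaining factors form a translate of $\Delta_{(h_0'+k_0)-(h_0+k_0')}\Theta$, evaluated at $n+\sum_{l\ge1}(h_l+k_l)$. So \eqref{gcs} gives the inequality.

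For the last assertion, apply this to the corresponding differences of $\Theta$ and use H\"older's inequality.
\end{proof}

\begin{lem}\label{iterate}
Let $J$ be a power of $2$. There are $C$ and $j\ge2$, depending only on $J$, such that
\[
\bigl(\E_\iota U(\Theta;\nu_1^\iota,\nu_2^\iota)\bigr)^C\le\E\,U(\Theta;\widetilde\nu_1,\dots,\widetilde\nu_j).
\]
On the right we average over finitely many independent copies of $\iota$. Each $\widetilde\nu_l$ is the convolution of the measures $\nu_1^\iota$, or of the measures $\nu_2^\iota$, attached to $J$ distinct copies.
\end{lem}

\begin{proof}
Start with any list of measures depending on one index, and call its entries plain. Suppose some index has $m\ge1$ plain entries. Hold the other indices fixed and apply Lemma \ref{concat}, with one of these entries as $\nu_0^\iota$. The index is replaced by two indices having $m-1$ plain entries each, and the plain entries of the other indices are not duplicated. So the process stops after boundedly many steps. At that point every entry is the convolution of two independent copies of an original entry.

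Now regard the tuple of all indices as a single index and start again. After $\log_2J$ rounds we obtain the lemma.
\end{proof}

\section{Bilinear forms in the Gaussian domain}

\begin{prop}\label{typeII}
Let $N^\varepsilon\le M\le N^{1/2-\varepsilon}$, and let $\alpha_\fm$ be $1$-bounded and supported on $\fm\sim M$. If
\[
\sum_\fn\Bigl|\sum_\fm\alpha_\fm w(\fm\fn)\Bigr|\gtrsim N^2,
\]
then $\D(f_1)\gtrsim1$.
\end{prop}

The proof takes this section and the next, and we assume the hypotheses throughout. Keep the notation \eqref{MRH}, and put $L=\lceil100R\rceil$ and $\G=\Z[i]/L\Z[i]$. We regard functions supported on $|\fn|\le3R$ as functions on $\G$, and write $\langle\Theta,\Theta'\rangle=\E_{\fn\in\G}\Theta(\fn)\overline{\Theta'(\fn)}$. Frequencies are elements of $L^{-1}\Z/\Z$. Put
\[
w_\fm(\fn)=\alpha_\fm w(\fm\fn),\qquad \W=\E_\fm w_\fm .
\]
The $w_\fm$ form a product family. By the hypothesis and Cauchy's inequality,
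\begin{equation}\label{start}
\E_\fm\langle\W,w_\fm\rangle=\langle\W,\W\rangle\gtrsim1 .
\end{equation}

Let $\nu[\fm]$ be the law of $s\fm$ for $s$ uniform in $\{1,\dots,H\}$. For every product family and every $1$-bounded $\Theta$ on $\G$ we have
\begin{equation}\label{vN}
|\langle\Theta,W_\fm\rangle|^4\le U\bigl(\Theta;\nu[\overline\fm],\nu[i\overline\fm]\bigr).
\end{equation}
To see this, write the inner product as a sum over $\Z[i]$, shift $\fn$ by $s\overline\fm+it\overline\fm$, and average over $1\le s,t\le H$. Then $W_\fm$ becomes $F_a(\re\fm\fn+sP)F'_\fm(\im\fm\fn+tP)$, which is degenerate in $(s,t)$. Only points $|\fn|\le5R$ contribute, and they are distinct in $\G$. Thus \eqref{gcs} gives \eqref{vN}.

From now on the entries of $\bh$ are uniform in the \emph{real} subgroup $\G_1=\Z/L\Z$ of $\G$. Put
\[
U_j(\Theta)=\E_{\bh\in\G_1^j}\bigl|\E_{\fn\in\G}\Delta_\bh\Theta(\fn)\bigr|^2 .
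\]

\begin{lem}\label{control}
We have $U_j(\W)\gtrsim1$ for some $j\ge1$ depending only on $\varepsilon$.
\end{lem}

\begin{proof}
By \eqref{start} and \eqref{vN} we have $\E_\fm U(\W;\nu[\overline\fm],\nu[i\overline\fm])\gtrsim1$. Apply Lemma \ref{iterate}. Each resulting measure $\widetilde\nu$ is distributed as $\nu[\fm_1]*\dots*\nu[\fm_J]$ with independent $\fm_l$. By Parseval's formula,
\begin{equation}\label{flat}
\E\ L^2\sum_{\fn\in\G}\widetilde\nu(\fn)^2=\sum_{\xi_1,\xi_2}\bigl(\E_{a,b}K(a\xi_1+b\xi_2)\bigr)^J .
\end{equation}

Let $0<t\le\frac12$. We claim that the inner average exceeds $t$ for only $O(t^{-C})$ pairs of frequencies, where $C=C(\varepsilon)$. If $t$ exceeds a suitable small negative power of $N$, we apply Lemma \ref{weyl} in each of $a$, $b$ with the other fixed. This gives $\|q_l\xi_l\|\ll t^{-O(1)}/L$ with $q_l\ll t^{-O(1)}$, and the claim follows. For smaller $t$ the trivial count $L^2$ suffices. Taking $J>C$, we find that \eqref{flat} is $O(1)$.

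By Markov's inequality we can now fix the indices so that $U(\W;\widetilde\nu_1,\dots,\widetilde\nu_j)\gtrsim1$ and $\sum_\fn\widetilde\nu_l(\fn)^2\lesssim L^{-2}$ for all $l$. The difference of two independent samples of $\widetilde\nu_l$ then takes each value with probability $\lesssim L^{-2}$. When this difference is fixed, the remaining average in $U$ is non-negative. So we may replace the $\widetilde\nu_l$, one after another, by the uniform measure on $\G$.

Finally, $|\E_\fn\Theta|^2\le\E_{n_2}|\E_{n_1}\Theta|^2$ for every $\Theta$. Hence $U$ does not decrease when the uniform measure on $\G$ is replaced by that on $\G_1$. Doing so in all entries but one gives $U_{j-1}(\W)\gtrsim1$.
\end{proof}

By a \emph{wave} we mean a function $\Omega(\fn)=e(\phi n_1)\varrho(n_2)$ on $\G$ with $\varrho$ $1$-bounded. Waves detect $U_1$. Indeed, for $1$-bounded $\Theta$ put
\[
\varrho_\phi(n_2)=\E_{n_1}\Theta(\fn)e(-\phi n_1),\qquad m_\phi=\E_{n_2}|\varrho_\phi(n_2)|^2 .
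\]
Then $\E_\fn\Delta_h\Theta(\fn)=\sum_\phi m_\phi e(\phi h)$ and $\sum_\phi m_\phi\le1$. Hence
\begin{equation}\label{U1}
U_1(\Theta)=\sum_\phi m_\phi^2\le\max_\phi m_\phi=\max_\phi\,\bigl\langle\Theta,\,e(\phi n_1)\varrho_\phi(n_2)\bigr\rangle .
\end{equation}

\begin{lem}\label{wave}
Let $W_\fm$ be a product family and $\Omega=e(\phi n_1)\varrho(n_2)$ a wave with $\E_\fm|\langle W_\fm,\Omega\rangle|\gtrsim1$. Then $|\E_{n_2}\varrho(n_2)e(-\phi_2n_2)|\gtrsim1$ for some frequency $\phi_2$.
\end{lem}

\begin{proof}
Apply \eqref{vN} to $\Omega$. The linear phase disappears after two differences, and we get
\[
\E_{k,k'}\,\E_{n_2}\,\Delta_k\Delta_{k'}\varrho(n_2)\gtrsim1,\qquad k=b(s-s'),\quad k'=a(t-t').
\]
The variables $k,k'$ are independent and at most $R$ in modulus. Each vanishes with probability $O(N^{-\varepsilon})$ and takes a value $m\ne0$ with probability $O(\tau(|m|)/L)$.

For fixed $k$ the average over $k',n_2$ lies in $[0,1]$. By Cauchy's inequality and the mean square bound for $\tau$, we may therefore take $k$ uniform modulo $L$. After that the average over $k,n_2$ lies in $[0,1]$ for each $k'$, and we do the same with $k'$. The average has now become the sum of the fourth powers of the moduli of the Fourier coefficients of $\varrho$. Parseval's formula completes the proof.
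\end{proof}

\section{Lowering the degree}

The first lemma is a form of the dual--difference interchange of [PP]. Degenerate functions of $\bh$ may also depend on $\fn$.

\begin{lem}\label{swap}
Let $j\ge1$, let $\Omega_\bh$ be a wave for each $\bh\in\G_1^j$, and let $\Gamma$ be degenerate. Suppose
\begin{equation}\label{corr}
\bigl|\E_\bh\E_\fn\,\W(\fn+\Sigma\bh)\,\Gamma(\fn,\bh)\,\overline{\Omega_\bh(\fn)}\bigr|\gtrsim1 .
\end{equation}
Then for many pairs $(\bh^0,\bh^1)$ there is a product family $W_\fm$ with
\[
\E_\fm\Bigl|\Bigl\langle W_\fm,\prod_\omega\mathcal C^{|\omega|}\Omega_{\bh^\omega}\Bigr\rangle\Bigr|\gtrsim1 .
\]
\end{lem}

\begin{proof}
Insert $\W=\E_\fm w_\fm$ and apply \eqref{gcs} for fixed $\fm,\fn$. This gives
\[
\E_{\bh^0,\bh^1}\E_\fm\E_\fn\prod_\omega\mathcal C^{|\omega|}\Bigl(w_\fm(\fn+\Sigma\bh^\omega)\,\overline{\Omega_{\bh^\omega}(\fn)}\Bigr)\gtrsim1 .
\]
Replace $\fn$ by $\fn-\Sigma\bh^0$, which multiplies each wave by a constant of modulus one. With $\mathbf k=\bh^1-\bh^0$, the factors $w_\fm$ then combine to
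\[
W_\fm(\fn)=\prod_\omega\mathcal C^{|\omega|}w_\fm(\fn+\omega\cdot\mathbf k).
\]
This vanishes unless the entries of $\mathbf k$ are represented by integers of modulus at most $6R$. In that case, as $L\ge100R$, it equals the same product formed in $\Z[i]$. Since $\mathbf k$ is real, $\re\fm(\fn+\omega\cdot\mathbf k)=\re\fm\fn+a\,\omega\cdot\mathbf k$. Hence $W_\fm$ is a product family, with
\[
F_a(u)=\prod_\omega\mathcal C^{|\omega|}f_1(u+a\,\omega\cdot\mathbf k).\qedhere
\]
\end{proof}

\begin{lem}\label{lower}
If $j\ge1$ and $U_{j+1}(\W)\gtrsim1$, then $U_j(\W)\gtrsim1$.
\end{lem}

\begin{proof}
We establish \eqref{corr} three times: with waves, with multiples of characters, and with constants.

We have $U_{j+1}(\W)=\E_\bh U_1(\Delta_\bh\W)$. The function $\Delta_\bh\W(\fn)$ is $\W(\fn+\Sigma\bh)$ times a degenerate function. So \eqref{U1} gives \eqref{corr} with
\[
\Omega_\bh(\fn)=e(\phi_1(\bh)n_1)\varrho_\bh(n_2),\qquad \varrho_\bh(n_2)=\E_{n_1}\Delta_\bh\W(\fn)\,e(-\phi_1(\bh)n_1),
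\]
for suitable frequencies $\phi_1(\bh)$.

By Lemmas \ref{swap} and \ref{wave}, the function $\prod_\omega\mathcal C^{|\omega|}\varrho_{\bh^\omega}$ has a Fourier coefficient of modulus $\gtrsim1$ for many pairs $(\bh^0,\bh^1)$. Fix $\bh^1$ so that this holds for many $\bh=\bh^0$. The factors with $\omega\ne0$ form a degenerate function of $\bh$. In the factor with $\omega=0$ we insert the definition of $\varrho_\bh$. We obtain a degenerate $\Gamma'$, frequencies $\phi_2(\bh)$, and a set $\mathcal H$ of many $\bh$ on which
\begin{equation}\label{chars}
\bigl|\E_\fn\W(\fn+\Sigma\bh)\,\Gamma'(\fn,\bh)\,e(-\phi_1(\bh)n_1-\phi_2(\bh)n_2)\bigr|\gtrsim1 .
\end{equation}
Put $\phi_2(\bh)=0$ off $\mathcal H$. Then \eqref{corr} holds with $\Omega_\bh=\epsilon_\bh\,e(\phi_1(\bh)n_1+\phi_2(\bh)n_2)$, where $\epsilon_\bh$ has modulus one on $\mathcal H$ and vanishes elsewhere.

Apply Lemma \ref{swap} again, followed by Lemma \ref{twist}(ii). Only $\lesssim1$ pairs of frequencies satisfy the conclusion of the latter. Hence, for many $(\bh^0,\bh^1)$ with $\bh^0\in\mathcal H$, the pair
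\[
\sum_\omega(-1)^{|\omega|}\bigl(\phi_1(\bh^\omega),\phi_2(\bh^\omega)\bigr)
\]
takes one and the same value. Fix $\bh^1$ suitably and solve for the term $\omega=0$. We see that, for many $\bh\in\mathcal H$, the exponential in \eqref{chars} agrees with a single degenerate function. Therefore
\[
\E_\bh\E_\fn\,\epsilon'_\bh\,\W(\fn+\Sigma\bh)\,\Gamma''(\fn,\bh)\gtrsim1
\]
with $\Gamma''$ degenerate and $|\epsilon'_\bh|\le1$.

By \eqref{gcs} we get $\E_{\bh^0,\bh^1}|\E_\fn\Delta_{\bh^1-\bh^0}\W(\fn)|\gtrsim1$, and so $U_j(\W)\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeII}]
Lemma \ref{control} and boundedly many uses of Lemma \ref{lower} give $U_1(\W)\gtrsim1$. By \eqref{U1}, Lemma \ref{wave} applies to the family $w_\fm$ and a wave with $\varrho(n_2)=\E_{n_1}\W(\fn)e(-\phi_1n_1)$. Its conclusion reads
\[
\bigl|\E_\fm\E_\fn\,w_\fm(\fn)\,e(-\phi_1n_1-\phi_2n_2)\bigr|\gtrsim1 .
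\]
Now Lemma \ref{twist}(i) gives $\D(f_1)\gtrsim1$.
\end{proof}

\section{Sums over primes}

We first record some properties of the model, for $Q\le N^{1/5}$. We have $|t_p|\le1$. More precisely, $t_p(n)=-1$ if $p\mid n$, and $0\le t_p(n)\le3/p$ otherwise. For each $u$ the congruence $u^2+v^2\equiv0\pmod p$ has at most two roots $v$. Hence
\begin{equation}\label{size}
\Lambda^\sharp(n)\ll\tau(n)(\log N)^3,\qquad \sum_{v\le N}|\Lambda^\sharp(u^2+v^2)|\ll N(\log N)^5 .
\end{equation}
Detecting $p\nmid|z|^2$ by M\"obius inversion in $\Z[i]$, we also get
\begin{equation}\label{modelI}
\Lambda^\sharp(|z|^2)=\sum_{\fd\mid z,\ |\fd|\le Q}\alpha_\fd,\qquad \alpha_\fd\ll\tau(\fd)(\log N)^3 .
\end{equation}

\begin{prop}\label{primes}
There are absolute constants $C$ and $0<\sigma\le1$ such that
\[
\sum_u\sum_vf_1(u)f_2(v)\Lambda(u^2+v^2)\ll N^2(\log N)^C\,\D(f_1)^\sigma .
\]
The same holds with $\Lambda^\sharp$ in place of $\Lambda$, if $Q\le N^{1/5}$.
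\end{prop}

\begin{proof}
Write the modulus of the sum as $\delta N^2(\log N)^7$. Trivially $\delta\le1/\log N$. Since $\D(f_1)\ge1/N$, we may assume \eqref{delta}, and we must show that $\D(f_1)\gtrsim1$. Fix $\eta<1/100$ as in Proposition \ref{middle}, and take $\varepsilon=\eta/2$. For $\Lambda^\sharp$ the claim follows from \eqref{modelI} and Proposition \ref{typeI}.

At a cost of $O(N(\log N)^2)$ we replace $\Lambda(|z|^2)$ by the von Mangoldt function of the ideal $(z)$. For ideals of norm at most $2N^2$, Heath-Brown's identity [HB1] expresses this function as
\[
\sum_{j=1}^3(-1)^{j-1}\binom3j\,\mu_0^{*j}*1^{*(j-1)}*\log .
\]
Here $\log$ is the logarithm of the norm, and $\mu_0$ is $\mu$ restricted to norms at most $(2N^2)^{1/3}$. Pass to generators $z_l$, and insert smooth dyadic partitions of unity $\psi(|z_l|/M_l)$, with $M_l\ge1$ and $\psi$ supported on $[\frac12,2]$. One of the $O((\log N)^6)$ resulting sums is $\gtrsim N^2$ in modulus. For that sum we have $N\lesssim\prod_lM_l\ll N$.

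Suppose first that a product of some of the $M_l$ lies in $[N^\eta,N^{1/2-\eta}]$. Group the corresponding variables into $\fm$ and the others into $\fn$. The coefficients are $\ll\tau^{O(1)}\log N$. The terms with $\tau(\fm)>Y$ or $\tau(\fn)>Y$ contribute $\ll N^2Y^{-1}(\log N)^{O(1)}$, so for a suitable $Y\lesssim1$ we may discard them. After normalizing the coefficients and choosing a dyadic range for $\fm$, we conclude by Proposition \ref{typeII}.

Suppose now that there is no such product. Then the $M_l$ below $N^\eta$ have product below $N^\eta$. Let $\fr$ be the product of the corresponding variables, so $|\fr|\le N^{2\eta}$. The other $M_l$ exceed $N^{1/2-\eta}$. There are one or two of them, and their variables do not carry $\mu_0$.

Let $\fn$ be the variable with the largest $M_l$, and write $z=\mathfrak c\fn$. The weight of $\fn$ is a smooth function of $|z|/|\mathfrak c|M_l$, and its gradient in $z$ is $\lesssim1/N$. Cut $[1,N]^2$ into squares of side $\delta^{C'}N$, and in this weight replace $z$ by a corner of its square. If $C'$ is large the error is negligible, and some square contributes $\gtrsim N^2$. Restrict $f_1,f_2$ to the sides of that square. The sum over $\fn$ is now the congruence sum $A_{\mathfrak c}$.

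If there is only one large variable, then $\mathfrak c=\fr$ and Proposition \ref{typeI} applies. If there are two, then $\mathfrak c=\fr\fm$. For each $\fr$ the weight of $\fm$, divided by $\log N$, is of the kind allowed in Proposition \ref{middle}. Summed over $\fr$, the terms $N^{2-10\eta}$ give $O(N^{2-5\eta})$, which is negligible. Therefore
\[
\sum_{|\fd|\le N^{1/2-\eta}}\tau(\fd)^{O(1)}|A_\fd|\gtrsim N^2,
\]
and Proposition \ref{typeI} applies again.
\end{proof}

\section{Proof of ACT}

Put $N=\sqrt x$ and $F(u,v)=(\Lambda-\Lambda^\sharp)(u^2+v^2)$, and let
\[
\mathcal B(f_1,f_2)=N^{-2}\sum_{u\le N}\sum_{v\le N}F(u,v)f_1(u)f_2(v).
\]

We begin with $1$-bounded $f_1,f_2$. Put $f(u)=N^{-1}\sum_vF(u,v)f_2(v)$. By \eqref{size} we have $f\ll(\log N)^5$. Cauchy's inequality and Proposition \ref{primes}, applied to a multiple of $\overline f$, give
\[
|\mathcal B(f_1,f_2)|^2\le\mathcal B(\overline f,f_2)\ll(\log N)^{O(1)}\Bigl(\frac1N+\max_{\mathcal P}|\mathcal B(1_{\mathcal P},f_2)|\Bigr)^\sigma .
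\]
Since $F$ is symmetric, we can treat $f_2$ in the same way. Hence
\begin{equation}\label{toAP}
\mathcal B(f_1,f_2)\ll(\log N)^{O(1)}\Bigl(\frac1N+\max_{\mathcal P_1,\mathcal P_2}|\mathcal B(1_{\mathcal P_1},1_{\mathcal P_2})|\Bigr)^{\sigma^2/4}.
\end{equation}

For the progressions we use Mitsui's form of the Siegel--Walfisz theorem [Mi]; see also [Ka]. Let $A_0$ be arbitrary, let $\mathcal I\subset[0,N]^2$ be a rectangle, and let $r\le(\log N)^{A_0}$ be a positive integer. Then
\begin{equation}\label{mitsui}
\sum_{\substack{z\in\mathcal I\\ z\equiv z_0\,(r)}}\Lambda(|z|^2)=\frac4\pi\,\frac{|\mathcal I|}{r^2}\prod_{p\mid r}\bigl(1+t_p(|z_0|^2)\bigr)+O\bigl(N^2(\log N)^{-A_0}\bigr).
\end{equation}
Here the product equals $r^2/|(\Z[i]/r)^\times|$ if $(z_0,r)=1$, and vanishes otherwise.

If $r\le Q$, then $\Lambda^\sharp$ satisfies the same formula with the error term $O(NQ^2r)$. Indeed, the terms $q\mid r$ of \eqref{model} give the main term. The function $t_p(|z|^2)$ has mean zero modulo $p$. So for squarefree $q\nmid r$ the function $t_q(|z|^2)1_{z\equiv z_0\,(r)}$ has period $qr$ and mean zero, and its sum over $\mathcal I$ is $O(Nqr)$.

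Let $A_1$ be large, and suppose $Q\ge(\log N)^{2A_1}$. If $\mathcal P_1$ or $\mathcal P_2$ has difference greater than $(\log N)^{A_1}$, then \eqref{size} gives $\mathcal B(1_{\mathcal P_1},1_{\mathcal P_2})\ll(\log N)^{5-A_1}$. Otherwise the same bound follows on splitting into classes modulo the product of the two differences. By \eqref{toAP}, given any $A_2$, we have
\[
\mathcal B(f_1,f_2)\ll(\log N)^{-A_2}
\]
for all $1$-bounded $f_1,f_2$, provided that the exponent $B$ in ACT is large enough.

Next assume only that $\sum|f_j|^2\le N$. Split each $f_j$ according as $|f_j|\le Y$ or not. The large values occupy a set $\mathcal U$ of at most $N/Y^2$ points. By \eqref{size} we have $\sum\sum|F|^4\ll N^2(\log N)^{O(1)}$, and so
\[
\sum_{u\in\mathcal U}\sum_{v\le N}|F(u,v)|^2\ll N^2Y^{-1}(\log N)^{O(1)} .
\]
By Cauchy's inequality,
\[
\mathcal B(f_1,f_2)\ll Y^2(\log N)^{-A_2}+Y^{-1/2}(\log N)^{O(1)} .
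\]
For $Y=(\log N)^{A_2/4}$ and $A_2$ large, this is $\ll(\log N)^{-A-1}$.

Finally, for positive integers $n$ we have
\[
1_{n\le x}=\int_0^1e(\theta n)\sum_{1\le m\le x}e(-\theta m)\,d\theta,
\]
and the sum over $m$ has $L^1$ norm $O(\log x)$. Apply the last bound, suitably normalized, to $f_1(\ell)=\gamma_\ell e(\theta\ell^2)$ and $f_2(2k)=\beta_ke(4\theta k^2)$, with $f_2=0$ at odd integers. This proves ACT.

\section{Derivation of VT}

Take $Q=(\log x)^B$ with $B$ large. Let $S_k^\sharp$ be the sum $S_k$ with $\Lambda^\sharp$ in place of $\Lambda$. Applying ACT with $\beta_k=\overline{S_k-S_k^\sharp}$ and using \eqref{gamma}, we get
\[
\sum_k|S_k-S_k^\sharp|^2\ll x^{3/2}(\log x)^{-A}.
\]

Let $T_p(k)$ be the mean of $t_p(4k^2+\ell^2)$ over the reduced classes $\ell\pmod p$. Splitting $\ell$ into classes modulo $q$ and using \eqref{gamma}, we find
\begin{equation}\label{Ssharp}
S_k^\sharp=\frac4\pi\sqrt{x-4k^2}\,\sum_{q\le Q}\mu^2(q)\prod_{p\mid q}T_p(k)+O\bigl(\sqrt x(\log x)^{-A}\bigr).
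\end{equation}
The congruence $4k^2+\ell^2\equiv0\pmod p$ has two reduced roots if $p\equiv1\pmod4$ and $p\nmid k$, and none otherwise. Hence
\[
1+T_p(k)=\begin{cases}
2,&p=2,\\
(1-p^{-2})^{-1},&p\equiv3\ (4),\\
(1-3/p)(1-1/p)^{-3},&p\equiv1\ (4),\ p\nmid k,\\
(1-1/p)^{-2},&p\equiv1\ (4),\ p\mid k.
\end{cases}
\]
Thus $\frac4\pi\prod_p(1+T_p(k))=\mathfrak S(k)$ and $T_p(k)\ll(p,k)p^{-2}$. The terms $q>Q$ missing from the sum in \eqref{Ssharp} total
\begin{equation}\label{tail}
\ll\sum_{q>Q}(q,k)\,q^{-7/4}\ll\tau(k)Q^{-3/4}.
\end{equation}
Squaring and summing over $k$, we obtain VT.

\section{Derivation of MT}

Put $f(t)=\sqrt{x-4t^2}$ for $0\le t\le\sqrt x/2$, and $f(t)=0$ beyond. By VT and Cauchy's inequality,
\begin{equation}\label{transfer}
G(x)=\sum_k\beta_k\mathfrak S(k)f(k)+O\bigl(x(\log x)^{-A}\bigr)
\end{equation}
whenever $\sum_{k\le\sqrt x}|\beta_k|^2\ll\sqrt x(\log x)^{O(1)}$. This covers \eqref{beta} at any level, since $|\beta_k|\le\tau(k)$.

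We have $\mathfrak S(k)=\frac{8c}\pi\sum_{d\mid k}s(d)$. Here $s$ is multiplicative and supported on the squarefree products of primes $p\equiv1\pmod 4$, with $s(p)=2/(p-3)$. For $m\ge1$,
\[
\sum_{m\mid k}f(k)=\int_0^{\sqrt x/2}\Bigl\lfloor\frac tm\Bigr\rfloor|f'(t)|\,dt=\frac{\pi x}{8m}-\vartheta_m,\qquad
\vartheta_m=\int_0^{\sqrt x/2}\Bigl\{\frac tm\Bigr\}|f'(t)|\,dt .
\]
For squarefree $h$, a comparison of Euler factors gives
\[
c\sum_d\frac{s(d)}{[d,h]}=\frac ch\prod_{p\mid h}(1+s(p))\prod_{p\nmid h}\Bigl(1+\frac{s(p)}p\Bigr)=\kappa g(h).
\]
Therefore
\[
G(x)=\kappa Vx-\sum_h\lambda_hr_h+O\bigl(x(\log x)^{-A}\bigr),\qquad r_h=\frac{8c}\pi\sum_ds(d)\vartheta_{[d,h]}\ge0 .
\]
Both assertions of MT will follow once we show that
\begin{equation}\label{R}
\mathcal R=\sum_{h\le y}\mu^2(h)r_h\asymp y\sqrt x\log\frac{2\sqrt x}y .
\end{equation}

We use the standard estimate $\sum_{d\le D}s(d)\asymp\prod_{p\le D}(1+s(p))\asymp\log2D$, valid for $D\ge1$. Clearly $\vartheta_m\le\min(\sqrt x,x/m)$. Hence, for $h\le\sqrt x$,
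\[
r_h\ll\sum_{d_1\mid h}s(d_1)\sum_{d_2}s(d_2)\min\Bigl(\sqrt x,\frac x{hd_2}\Bigr)\ll\mathfrak S(h)\sqrt x\log\frac{2\sqrt x}h .
\]
As $\mathfrak S(h)$ is bounded on average, this gives the upper bound in \eqref{R}.

We have $|f'|\ge1$ on $[\sqrt x/4,\sqrt x/2)$, so $\vartheta_m\gg\sqrt x$ for $m\le\sqrt x$. Keeping only the terms $d\le\sqrt x/y$, we get $r_h\gg\sqrt x\log(2\sqrt x/y)$ for every $h\le y$. This gives the lower bound and completes the proof of MT.

\section{Derivation of Theorem $G_r$}

Use \eqref{transfer} with $\beta=\Lambda_r$ and $\gamma=\Lambda$. The number $\Lambda_r(k)$ is the $r$-th derivative at $t=0$ of $k^t\prod_{p\mid k}(1-p^{-t})$. For a complex variable $z$ with $\re z>1$, Euler products therefore give
\[
\sum_k\frac{\Lambda_r(k)}{k^z}\sum_{d\mid k}s(d)=\frac{\partial^r}{\partial t^r}\bigg|_{t=0}\frac{\zeta(z-t)}{\zeta(z)}\prod_p\Bigl(1+s(p)\frac{p^t-1}{p^z-1}\Bigr).
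\]
The last product is holomorphic and bounded for $\re z\ge\frac12$ and $|t|\le\frac14$, and it equals $1$ at $t=0$. So the series has a pole at $z=1$ with leading term $r!\,(z-1)^{-r}$. Contour integration in the classical zero-free region of $\zeta$ gives
\[
\sum_{k\le K}\Lambda_r(k)\mathfrak S(k)=\frac{8c}\pi K\widetilde P_r(\log K)+O\bigl(K(\log K)^{-A}\bigr),
\]
where $\widetilde P_r$ has degree $r-1$ and leading coefficient $r$. Partial summation against $f$, whose integral is $\pi x/8$, proves Theorem \ref{Gr}.

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

Zero-free half-planes have recently been announced for Dirichlet $L$-functions and for the finite order Hecke $L$-functions of $\Q(\sqrt{-3})$ in [Op], and for further number fields in [Li]. We do not rely on these preprints, and we state what we need for $\Q(i)$ as a hypothesis. No angular characters are required.

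\begin{thmA}
Suppose there is $\frac12\le\sigma_0<1$ such that no Hecke $L$-function of $\Q(i)$ with a character of finite order vanishes in $\re s>\sigma_0$. Let $\gamma=\Lambda$, and let $\beta$ satisfy \eqref{beta} with $y=x^\theta$, $\theta<\frac12$. Then
\[
G(x)=\kappa Vx+O(x^{1-\sigma'})
\]
for some $\sigma'>0$ depending only on $\theta$ and $\sigma_0$.
\end{thmA}

\begin{proof}
The hypothesis covers the Dirichlet $L$-functions, by composition with the norm. So the prime number theorem in progressions holds up to $N=\sqrt x$ with the error $O(N^{\sigma_0+o(1)})$, for moduli at most $x$. Likewise \eqref{mitsui} holds with the error $O(x^{\sigma_0+o(1)})$ when $\mathcal I$ is replaced by the full disc $|z|^2\le x$.

Let $D$ be a sufficiently small power of $x$, and take $Q=2D^2$. With the ordinary Ramanujan sums $c_q$, put
\[
\beta_k^\sharp=\sum_{q\le D}c_q(k)\sum_{q\mid h}\frac{\lambda_h}h,\qquad
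\gamma_\ell^\sharp=\sum_{q\le D}\frac{\mu(q)}{\varphi(q)}c_q(\ell).
\]
Both are $\ll x^{o(1)}$ on $[1,N]$.

On a progression of difference $r$, the function $c_q$ is constant if $q\mid r$, and has sum $O(q^2)$ otherwise. Hence, if $r\le D$, the sums of $\beta-\beta^\sharp$ and $\gamma-\gamma^\sharp$ over a progression in $[1,N]$ are $\ll(y+D^2+N^{\sigma_0})x^{o(1)}$. If $r>D$ they are trivially $\ll Nx^{o(1)}/D$. Thus the bias of each difference is at most a negative power of $x$.

Cut the quarter disc into squares of side $N/Z$, where $Z$ is a very small power of $x$. Estimate the squares on the boundary trivially. On the others use Proposition \ref{primes}, in either coordinate. This shows that, up to an error with a power saving, we may replace $\beta,\gamma$ by $\beta^\sharp,\gamma^\sharp$ in
\[
\mathop{\sum\sum}_{4k^2+\ell^2\le x}\beta_k\gamma_\ell\,(\Lambda-\Lambda^\sharp)(4k^2+\ell^2).
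\]

The new weights are even functions, so we may extend the sum to the full disc. The axes contribute $\ll Q^{O(1)}x^{1/2+o(1)}$. Each product $c_q(k)c_{q'}(\ell)$ depends only on $\ell+2ki$ modulo $2qq'\le Q$. In each such class $\Lambda$ and $\Lambda^\sharp$ have the same main term, as in Section 9. So the sum is $\ll Q^{O(1)}x^{\sigma_0+o(1)}$, which saves a power of $x$.

It remains to evaluate $\sum_k\beta_kS_k^\sharp$. The error term in \eqref{Ssharp} is now $O(Q^2N^{\sigma_0+o(1)})$, and \eqref{tail} saves a power of $x$. The computation of Section 11 gives $\kappa Vx$ with the further error $O(x^{1/2+\theta}\log x)$. This proves the theorem.
\end{proof}

\small
\begin{thebibliography}{FrIw2}

\bibitem[AW]{AW} N. Achenjang and K. Woo, Prime values of linear forms and a quadratic form: one proof and two arithmetic applications, arXiv:2611.16062.

\bibitem[BEG]{BEG} M. Bj\"orklund, M. Einsiedler and A. Gorodnik, Quantitative multiple mixing, {\it J. Eur. Math. Soc.} {\bf 22} (2020), 1475--1529.

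\bibitem[FoIw]{FoIw} E. Fouvry and H. Iwaniec, Gaussian primes, {\it Acta Arith.} {\bf 79} (1997), 249--287.

\bibitem[FrIw1]{FrIw1} J. Friedlander and H. Iwaniec, The polynomial $X^2+Y^4$ captures its primes, {\it Ann. of Math.} {\bf 148} (1998), 945--1040.

\bibitem[FrIw2]{FrIw2} J. Friedlander and H. Iwaniec, Coordinate distribution of Gaussian primes, {\it J. Eur. Math. Soc.} {\bf 24} (2022), 737--772; arXiv:1811.05507.

\bibitem[GS]{GS} B. Green and M. Sawhney, Primes of the form $p^2+nq^2$, arXiv:2410.04189.

\bibitem[GT]{GT} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, {\it Ann. of Math.} {\bf 175} (2012), 465--540.

\bibitem[HB1]{HB1} D.R. Heath-Brown, Prime numbers in short intervals and a generalized Vaughan identity, {\it Canad. J. Math.} {\bf 34} (1982), 1365--1377.

\bibitem[HB2]{HB2} D.R. Heath-Brown, The ternary Goldbach problem, {\it Rev. Mat. Iberoamericana} {\bf 1} (1985), 45--59.

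\bibitem[HL]{HL} D.R. Heath-Brown and X. Li, Prime values of $a^2+p^4$, {\it Invent. Math.} {\bf 208} (2017), 441--499.

\bibitem[Ka]{Ka} W. Kai, Notes on Mitsui's prime number theorem with Siegel zeros, arXiv:2209.11816.

\bibitem[KKL]{KKL} N. Kravitz, B. Kuca and J. Leng, Quantitative concatenation for polynomial box norms, preprint (2024).

\bibitem[Ku]{Ku} B. Kuca, Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control, {\it Adv. Math.} {\bf 448} (2024).

\bibitem[Li]{Li} B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.

\bibitem[Ma]{Ma} J. Marklof, Fine-scale statistics for the multidimensional Farey sequence, in {\it Limit Theorems in Probability, Statistics and Number Theory}, Springer, 2013.

\bibitem[Me]{Me} J. Merikoski, On Gaussian primes in sparse sets, {\it Compositio Math.} {\bf 161} (2025), 181--243.

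\bibitem[Mi]{Mi} T. Mitsui, Generalized prime number theorem, {\it Jap. J. Math.} {\bf 26} (1956), 1--42.

\bibitem[Op]{Op} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\re s>7/8$, preprint (2026), github.com/openai/math.

\bibitem[PP]{PP} S. Peluse and S. Prendiville, Quantitative bounds in the nonlinear Roth theorem, {\it Invent. Math.} {\bf 238} (2024).

\bibitem[Pr]{Pr} K. Pratt, Primes from sums of two squares and missing digits, {\it Proc. London Math. Soc.} {\bf 120} (2020), 770--830.

\end{thebibliography}
\end{document}
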